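\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hol}{\mathsf{h}}
\newcommand{\bd}{\partial}
\newcommand{\bbd}{\bar{\partial}}
\newcommand{\ox}{\otimes}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mil}{\operatorname{Mil}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\title[The complement of the dual variety]{Homotopy groups of the complement of the dual variety as symplectic invariants}
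\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{abstract}
We prove a Hamm--L\^e hyperplane section theorem for the spaces of uniformly transverse, asymptotically holomorphic sections on an integral symplectic manifold of any dimension. It follows that the homotopy groups of these spaces stabilize to symplectic invariants, as proposed by Amor\'os, Mu\~noz and Presas. For a projective manifold we identify them with the homotopy groups of the discriminant complement. Hence, in high degree, the fundamental group and each higher homotopy group of the space of smooth hypersurfaces depend only on the underlying polarized symplectic manifold.
\end{abstract}

\maketitle

\section{Introduction}

This article studies the homotopy groups of the space of Donaldson hypersurfaces of a symplectic manifold, and compares them with those of the space of smooth hypersurfaces of a projective variety. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, let $L$ be a hermitian line bundle with a connection of curvature $-i\omega$, and let $J$ be a compatible almost complex structure. Amor\'os, Mu\~noz and Presas \cite{AMP} introduced the space $M^*_{\e,k,J}$ of $\e$-transverse sections of $L^{\ox k}$ with $C^3$-bounds $1$ as a symplectic counterpart of the complement of the dual variety (the definitions are recalled in Section \ref{sec:tools}). They asked whether its homotopy groups yield symplectic invariants, and whether it obeys an analogue of the following classical result.

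\begin{theorem}[Zariski, Hamm--L\^e \cite{HL}; see {\cite[II.1.2]{GM}}]\label{thm:classical}
Let $U\subset\CP^N$ be the complement of a hypersurface and $H$ a generic linear subspace of dimension $j$. Then the pair $(U,U\cap H)$ is $j$-connected. The same holds for any $H$ of dimension $j$ if it is replaced by a small neighborhood.
\end{theorem}

The existence theorem of Donaldson \cite{Do96} and the uniqueness theorem of Auroux \cite{Au97} concern $\pi_0$, and perturbation alone cannot go further. A perturbation making a loop uniformly transverse may drag it across the dual variety, and the singular members of a two-parameter family cannot be perturbed away at all.

Our first result is the symplectic version of Theorem \ref{thm:classical}. Asymptotically holomorphic sections are only meaningful up to small errors, so we prove the form that uses a neighborhood. Let $\Gamma_k$ be the space of sections of $L^{\ox k}$, normed by their $C^3$-bounds. We work with the cone $X_\e=\C^*\cdot M^*_{\e,k,J}$, which has the homotopy type of $M^*_{\e,k,J}$. For a linear subspace $V\subset\Gamma_k$ put
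$$
N_\delta(V)=\{s\in\Gamma_k:\ \dist(s,V)<\delta\|s\|\}.
$$

\begin{theorem}\label{thm:HL}
Given $j\ge0$, $0<\delta<1$ and $\e>0$, there is $\e'>0$ such that the following holds for $k$ large enough. For every $V\subset\Gamma_k$ of complex dimension $j+1$ and every $l\le j$, any map
$$
(D^l,\bd D^l)\to (X_\e,X_\e\cap N_\delta(V))
$$
is homotopic in $X_{\e'}$, relative to the boundary, to a map into $N_\delta(V)$.
\end{theorem}

From this we obtain the invariants. Let $\Gamma_s(L^{\ox k})$ be the space of sections that vanish transversely along a symplectic submanifold. As in \cite{AMP}, let $\pi_{\e,k,J}$ be the image of $\pi_1(M^*_{\e,k,J})$ in $\pi_1(\PP\Gamma_s(L^{\ox k}))$. Base points are always taken in $X_a$, for some $a>0$ independent of $k$.

\begin{theorem}\label{thm:inv}
Fix $l\ge1$. If $\e$ is small enough, and $\e'$ is small enough in terms of $\e$, then the groups
$$
\Pi_l(M,k)=\im\big(\pi_l(X_\e)\to\pi_l(X_{\e'})\big)
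$$
depend only on $(M,\omega,c_1(L))$. That is, any two choices of $\e$, $\e'$, $J$, connection and base points give isomorphic groups for all large $k$. In the same sense, the subgroup $\pi_{\e,k,J}$ is independent of $\e$ and $J$, up to change of base point.
\end{theorem}

The last assertion is the problem left open in \cite[Section 6]{AMP}.

Suppose now that $J$ is integrable. Let $U_k\subset H^0(M,L^{\ox k})$ be the set of sections transverse to zero, so that $\PP U_k$ is the complement of the dual variety.

\begin{theorem}\label{thm:kahler}
If $M$ is K\"ahler, then $\Pi_l(M,k)\cong\pi_l(U_k)$ for $k$ large enough. Moreover there is $\e>0$ such that, for all large $k$, every map from a finite complex of dimension at most $l$ to $U_k$ is homotopic in $U_k$ to a map into $U_k\cap X_\e$.
\end{theorem}

Thus every $l$-parameter family of smooth hypersurfaces of degree $k$ can be deformed, without ever becoming singular, to a family with second fundamental forms $O(k^{1/2})$. The constant does not depend on the family. The main application is a statement in algebraic geometry.

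\begin{corollary}\label{cor:main}
Let $L_i\to M_i$, $i=0,1$, be ample line bundles on projective manifolds, with K\"ahler forms $\omega_i$ representing $2\pi c_1(L_i)$. Suppose that there is a symplectomorphism $M_0\to M_1$ pulling $c_1(L_1)$ back to $c_1(L_0)$ in integral cohomology. Then, for each $l$ and all large $k$, the spaces of smooth divisors in $|L_0^{\ox k}|$ and $|L_1^{\ox k}|$ have isomorphic $l$-th homotopy groups.
\end{corollary}

Symplectomorphic projective manifolds need not be deformation equivalent \cite{Cat}, so there is in general no algebraic relation between the two dual varieties. The corresponding statement for homology follows from a theorem of Aumonier \cite{Aum}, which identifies the homology of $U_k$ in a range with that of the space of nowhere vanishing sections of the $1$-jet bundle. That space has cyclic fundamental group, whereas $\pi_1(U_k)$ is large. The study of this group goes back to Dolgachev and Libgober \cite{DL}. L\"onne \cite{Lon} gave a presentation for $M=\CP^n$, and Banerjee and Salter \cite{BS} showed that for simply connected surfaces it maps onto a finite index subgroup of the mapping class group.

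Finally, the case of Theorem \ref{thm:classical} singled out in \cite{AMP} holds without passing to a neighborhood.

\begin{theorem}\label{thm:pencil}
Every Donaldson pencil has an arbitrarily $C^3$-small perturbation, with critical values $\lambda_1,\dots,\lambda_N\in\C$, such that for large $k$ all its other members are smooth symplectic hypersurfaces and $\pi_1(\C-\{\lambda_i\})$ surjects onto $\Pi_1(M,k)$. For small $\e$ and large $k$, the group $\pi_{\e,k,J}$ is exactly the image of $\pi_1(\CP^1-\{\lambda_i\})$ in $\pi_1(\PP\Gamma_s(L^{\ox k}))$.
\end{theorem}

One inclusion was obtained for monodromy groups in \cite[Theorem 4.2]{AMP}. Theorem \ref{thm:pencil} answers \cite[Question 6.1]{AMP} for pencils. For larger linear systems that question also asks for injectivity into the homotopy groups of the space of \emph{all} symplectic hypersurfaces. We do not prove this; see Question \ref{question}.

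The paper is organized as follows. Section \ref{sec:tools} collects the analytic tools. In Section \ref{sec:local} we consider sections whose nearly singular points are sparse in $M$. Near such a section the symplectic dual variety has a holomorphic equation, and there is a flow that moves away from it at a rate independent of $k$. Section \ref{sec:sparse} shows that a family with any fixed number of parameters can be made sparse. Theorem \ref{thm:HL} is proved in Section \ref{sec:HL}, by applying a local Lefschetz theorem a bounded number of times and using the flow after each one. Theorems \ref{thm:inv} and \ref{thm:kahler} and Corollary \ref{cor:main} are proved in Section \ref{sec:inv}, and Theorem \ref{thm:pencil} in Section \ref{sec:pencil}.

\section{Asymptotically holomorphic sections and their limits}\label{sec:tools}

Distances, volumes and derivatives on $M$ refer to $g_k=k\,\omega(\cdot,J\cdot)$. A ball of radius $D\ge1$ contains at most $CD^{2n}$ points of any $1$-separated set. For a smooth section $s$ of $L^{\ox k}$ put
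$$
|s|_*=\max\Big\{\max_{0\le r\le3}|\nabla^rs|,\ \max_{0\le r\le 2}k^{1/2}|\nabla^r\bbd s|\Big\},\qquad \|s\|=\sup_M|s|_*.
$$
This is the norm of $\Gamma_k$. The section $s$ is \emph{$\e$-transverse} if at each point either $|s|\ge\e$ or $\nabla s$ has a right inverse of norm at most $\e^{-1}$. Let $\tau(s)\ge0$ be the largest such $\e$. It is $1$-Lipschitz for the $C^1$-norm. Then
$$
M^*_{\e,k,J}=\{\|s\|\le1,\ \tau(s)\ge\e\},\qquad X_\e=\{s\ne0,\ \tau(s)\ge\e\|s\|\},
$$
and both deformation retract onto the same subset of the unit sphere. For large $k$ we have $X_\e\subset\Gamma_s(L^{\ox k})$, since $|\bbd s|<|\bd s|$ along the zero set.

We treat two cases together. In the \emph{symplectic case} $\cH_k=\Gamma_k$. In the \emph{holomorphic case} $J$ is integrable and $\cH_k=H^0(M,L^{\ox k})$. A sequence of subsets of $\cH_k$ is \emph{bounded} if the norms are bounded independently of $k$. It is \emph{uniformly transverse} if $\tau$ has a positive lower bound independent of large $k$. Since $\bbd s_k\to0$, a bounded sequence has $\tau(s_k)\to0$ if and only if $\min_M(|s_k|+|\nabla s_k|)\to0$.

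Constants do not depend on $k$, and sequences may be indexed by any infinite set of degrees. When $J$ runs through a smooth path, we read the index $k$ as the pair $(k,J)$. The proofs are unchanged, so the constants of the symplectic case are uniform along the path.

\medskip

The \emph{flat model} is the trivial line bundle on $\C^n$ with norm $|f|_0=|f|e^{-|z|^2/4}$ and its Chern connection. Unitary affine maps lift to automorphisms of it. In particular, the translate of $f$ by $z$ is
$$
f^{[z]}(w)=f(w-z)\exp(w\cdot\bar z/2-|z|^2/4).
$$
As in \cite{Do96}, choose at each $x\in M$ a chart $\Phi_x$ with $\Phi_x(0)=x$ and a trivialization of $L^{\ox k}$, so that all the structures converge to those of the flat model, smoothly on compact sets and uniformly in $x$. In the holomorphic case we choose them holomorphic. Write $s_x$ for the function representing $s$. The transition maps between charts at bounded distance subconverge to automorphisms of the flat model.

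The following point of view on Donaldson's theory is taken from Mohsen \cite{Mo}.

\begin{definition}
A \emph{flat limit} of a bounded sequence $G_k\subset\cH_k$ is a limit, along a subsequence, of functions $(s_k)_{x_k}$ with $s_k\in G_k$ and $x_k\in M$.
\end{definition}

By Ascoli's theorem every such sequence subconverges, in $C^2$ on compact sets, to an entire function with $|f|_0$ bounded. The flat limits of $G_k$ form a compact set for locally uniform convergence.

A \emph{singular zero} of $f$ is a point where $f=df=0$. Let $\Mil_r(f)\in[0,\infty]$ be the sum of the Milnor numbers of the singular zeros in the closed ball $\bar B_r$. It is upper semicontinuous in $f$.

For a fixed radius $r$, let $\hol_xs$ be the Cauchy integral of $s_x$ over the torus $\{|z_i|=2r\}$. It is holomorphic near $\bar B_r$ and linear in $s$. It is bounded by a constant times the supremum of $|s|$ on a ball of bounded radius about $x$. Flat limits are holomorphic, so
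\begin{equation}\label{eq:hol}
|\hol_xs-s_x|_{C^1(\bar B_r)}=o(1)\|s\|\qquad(k\to\infty),
\end{equation}
uniformly in $x$ and $s$. In the holomorphic case $\hol_xs=s_x$.

Let $\Pol_d$ be the space of polynomials on $\C^n$ of degree at most $d$, with a $U(n)$-invariant hermitian norm.

\begin{lemma}\label{lem:peak}
There are $\nu>0$ and, for large $k$, linear operators $K=K_J$ from bounded sections of $L^{\ox k}$ to $\cH_k$, with the following properties.
\begin{enumerate}
\item $\|Ks\|\le C\sup|s|$. In the holomorphic case $K$ is the identity on $\cH_k$.
\item For each $\theta>0$ there is $\theta'>0$ such that, for large $k$, the bounds $|s|_{C^2}\le1$ and $|\bbd s|\le\theta'$ imply $|Ks-s|_{C^1}\le\theta$.
\item For $y\in M$ and $Q\in\Pol_d$ there is a \emph{peak section} $\sigma_{y,Q}\in\cH_k$, linear in $Q$, with
$|\sigma_{y,Q}|_*(x)\le C_d|Q|e^{-\nu d(x,y)}$.
In the chart at $y$ it converges to $Q$, uniformly in $y$.
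\end{enumerate}
\end{lemma}

\begin{proof}
Let $s^{\rm ref}_y$ be the cut-off Gaussian section of \cite[Proposition 11]{Do96}. It converges to $1$ in the chart at $y$, and $|s^{\rm ref}_y|_*$ has Gaussian decay. In the symplectic case put
$$
Ks=(2\pi)^{-n}\int_M\langle s(y),s^{\rm ref}_y(y)\rangle\, s^{\rm ref}_y\,dy.
$$
In the holomorphic case let $K$ be the Bergman projection. In both cases the $|\cdot|_*$-norm of the kernel is at most $Ce^{-2\nu d(x,y)}$, and the kernel converges in charts to the reproducing kernel of the flat model. For the Bergman kernel these two facts are \cite[Theorem 0.1]{MM} and \cite[Theorem 4.18]{DLM}. This gives (i). A sequence of counterexamples to (ii) would subconverge to a bounded holomorphic section of the flat model not reproduced by its kernel, which is absurd. For (iii), apply $K$ to $(Q\circ\Phi_y^{-1})s^{\rm ref}_y$.
\end{proof}

We shall patch constructions over a box $P$ of dimension $l$ by means of a \emph{coloring}. This consists of continuous functions $\chi_i,\tilde\chi_i:P\to[0,1]$, $1\le i\le2^l$, with $\max_i\chi_i=1$ and $\tilde\chi_i=1$ on the support of $\chi_i$. Each $\tilde\chi_i$ is supported in the relative interior of a union of disjoint boxes, said to have color $i$. Coloring the cells of a grid by the parities of their coordinates gives colorings with arbitrarily small boxes.

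\section{A local equation for the dual variety}\label{sec:local}

In the projective case the dual variety is defined, near a hypersurface with isolated singularities, by the product of the small critical values of its local equations. We need a version of this that is uniform in $k$. We begin with two lemmas on $\C^n$.

Let $f$ be entire, and let $Z$ be a non-empty finite set of isolated singular zeros, of total Milnor number $q$. Let $\Omega$ be a union of disjoint balls centered at the points of $Z$ whose closures contain no other critical point, and let $B\supset\bar\Omega$ be a ball. A holomorphic function $g$ uniformly close to $f$ on $B$ has critical points $x_1,\dots,x_q$ in $\Omega$, listed with multiplicity. Put $\Delta_Z(g)=\prod_ig(x_i)$.

\begin{lemma}\label{lem:loj}
The function $\Delta_Z$ is holomorphic near $f$, and
\begin{equation}\label{eq:dDelta}
d\Delta_Z(g)\,h=\sum_ih(x_i)\prod_{i'\ne i}g(x_{i'}).
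\end{equation}
There are polynomials $e_1,\dots,e_q$ and constants $c>0$, $0<\alpha<1$ such that $\max_a|d\Delta_Z(g)\,e_a|\ge c|\Delta_Z(g)|^\alpha$ for all $g$ near $f$.
\end{lemma}

\begin{proof}
The algebra $\mathcal A_g=\bigoplus_{x\in\Omega}\mathcal O_x/(\bd_1g,\dots,\bd_ng)$ has dimension $q$. Choose polynomials $e_a$ forming a basis of $\mathcal A_f$. We use the Grothendieck residue \cite[Chapter 5]{GH}. The sum $\Res_g(h)$ of the residues of $h\,dz/\bd_1g\cdots\bd_ng$ in $\Omega$ depends only on the class of $h$ in $\mathcal A_g$. For $g$ near $f$ it is an integral over a fixed cycle, so it is holomorphic in $(g,h)$. By local duality the matrix $\Res_g(e_ae_b)$ is invertible at $g=f$, and hence nearby. So the $e_a$ form a basis of $\mathcal A_g$, and the coordinate vector $c(g,h)\in\C^q$ of $h$ in this basis is holomorphic in $(g,h)$.

Now $\Delta_Z(g)$ is the determinant of multiplication by $g$ on $\mathcal A_g$, so it is holomorphic. Formula \eqref{eq:dDelta} is clear when the critical points are nondegenerate, and follows in general by continuity. In particular $d\Delta_Z(g)\,h=0$ whenever $h$ vanishes in $\mathcal A_g$.

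For $g$ near $f$, solve on $[0,1]$ the differential equation in $\C^q$
$$
\dot y=c(g_t,g-f),\quad y(0)=0,\qquad\text{where } g_t=f+(1-t)(g-f)+y(t)\cdot e.
$$
Then $\dot g_t$ vanishes in $\mathcal A_{g_t}$, so $\Delta_Z(g_t)$ is constant. Putting $Y(g)=y(1)$ and $\Delta^0(y)=\Delta_Z(f+y\cdot e)$, we get $\Delta_Z=\Delta^0\circ Y$. The map $Y$ is holomorphic and $Y(f+y\cdot e)=y$. Hence $dY(g)$ has a bounded inverse on the span of the $e_a$ for $g$ near $f$. The claim follows from the \L ojasiewicz inequality $|d\Delta^0|\ge c|\Delta^0|^\alpha$, which holds near a zero of any analytic function \cite{Loj}.
\end{proof}

In the next lemma it is essential that the constants do not depend on how close together the points are.

\begin{lemma}\label{lem:interp}
For each $\mu\ge1$ there are $d$, $\rho$, $A\ge1$ with the following property. Let $Z\subset\C^n$ have at most $\mu$ points, and let $x_1,\dots,x_q$, $q\le\mu$, lie within distance $1$ of $Z$. Let $h$ be holomorphic with $|h|_0\le1$ on the $\rho$-neighborhood of $Z$. Then there is $Q=(Q_z)\in\Pol_d^Z$ with $|Q|\le A$ such that $\sum_zQ_z^{[z]}$ agrees with $h$ at every $x_i$.
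\end{lemma}

\begin{proof}
Divide the $x_i$ into classes by joining points at distance at most $1$. It suffices to interpolate $h$ on one class $I$ and zero on the remaining points. After a translation, $0\in Z$ and $I\subset\bar B_\mu$. Take $\rho=\sqrt n(\mu+2)$. Apply Lagrange interpolation to $h$ in each variable, with the coordinates of the points of $I$ as nodes. By Hermite's integral formula on circles of radius $\mu+1$, the result has degree and coefficients bounded in terms of $\mu$. It agrees with $h$ on $I$. Multiply it by
$$
1-\prod_{x\in I}\Big(1-\prod_{x_i\notin I}\frac{\langle w-x_i,x-x_i\rangle}{|x-x_i|^2}\Big).
$$
This polynomial in $w$ is $1$ on $I$ and $0$ at the other $x_i$. Its coefficients are bounded because $|x|\le\mu$ and $|x-x_i|>1$.
\end{proof}

Fix $\mu$ and the corresponding $d,\rho,A$. By Lemma \ref{lem:peak} there is $C(\mu)$ such that, for $Y\subset M$ with at most $\mu$ points and $Q\in\Pol_d^Y$ of norm $1$,
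\begin{equation}\label{eq:decay}
\Big|\sum_{y\in Y}\sigma_{y,Q_y}\Big|_*(x)\le C(\mu)e^{-\nu d(x,Y)}.
\end{equation}
Choose $S\ge4\rho$ so that, for all $k$, all $x$ and every $1$-separated set $\Lambda\subset M$,
\begin{equation}\label{eq:S}
\sum_{y\in\Lambda,\ d(x,y)\ge S/2}C(\mu)e^{-\nu d(x,y)}\le\frac1{8A}.
\end{equation}
Put $R(\mu)=2(\mu+1)(S+1)$.

\begin{definition}
A bounded sequence $G_k\subset\cH_k$ is \emph{sparse} if there is $\mu$ such that $\Mil_{R(\mu)}(f)\le\mu$ for all its flat limits $f$.
\end{definition}

By compactness and semicontinuity, the $\delta$-neighborhood of a sparse sequence is sparse for small $\delta$. A sparse section may still have of the order of $k^n$ singular points.

\begin{proposition}\label{prop:local}
Let $G_k$ be sparse. There are $r_0,c,N>0$ such that, for large $k$ and each $s_0\in G_k$, the ball $B(s_0,3r_0)\subset\cH_k$ carries finitely many holomorphic functions $\Delta_E$ with the following properties. Put $\Delta=\prod_E\Delta_E$ and $m=\min(1,\min_E|\Delta_E|)$.
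\begin{enumerate}
\item For each $a>0$ there is $b>0$ such that, for large $k$ and on all these balls, $\tau\ge a$ implies $m\ge b$, and $m\ge a$ implies $\tau\ge b$. In the holomorphic case, $\Delta(s)\ne0$ if and only if $s\in U_k$.
\item There are sections $\Theta_t(s)\in\cH_k$, defined and continuous for $t\in[0,r_0]$ and $s\in B(s_0,2r_0)-\{\Delta=0\}$, such that
$$
\|\Theta_t(s)-s\|\le t,\qquad m(\Theta_t(s))\ge\max\{m(s),\,ct^N\}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Write $R=R(\mu)$ and $B=B_{R+\rho+1}$, and define $\hol_x$ using this ball.

\emph{Step 1: clusters.} Let $\Sigma(s_0)=\{|s_0|+|\nabla s_0|\le\theta\}\subset M$. If $\theta$ is small and $k$ large, no ball of radius $R/2$ contains $\mu+1$ points of $\Sigma(s_0)$ at mutual distances at least $1$. Otherwise a flat limit would have $\mu+1$ singular zeros in $\bar B_R$. Fix such a $\theta$.

Divide $\Sigma(s_0)$ into \emph{clusters} $E$ by joining points at distance at most $S$. A cluster lies within distance $R/2$ of any of its points $x$. Indeed, a chain going further would meet the $\mu+1$ annuli $i(S+1)\le d(x,\cdot)\le i(S+1)+S$, $0\le i\le\mu$.

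\emph{Step 2: the functions.} For a flat limit $f$, let $Z_f$ be its set of singular zeros in $\bar B_R$. Choose balls $\Omega_z$ about them as in Lemma \ref{lem:loj}, of radius at most $1/2$. Choose $\beta_f>0$ so that every holomorphic $g$ with $\sup_B|g-f|\le3\beta_f$ satisfies the following:
\begin{itemize}
\item[(a)] Lemma \ref{lem:loj} applies, with $|\Delta_Z(g)|\le1$, for each non-empty $Z\subset Z_f$;
\item[(b)] the singular zeros of $g$ in $\bar B_R$ lie in $\bigcup\Omega_z$;
\item[(c)] $|g|_0+|\nabla g|_0\le\theta/2$ on $Z_f$.
\end{itemize}
Finitely many of the open $\beta_f$-balls cover the set of flat limits; call their centers \emph{models}. For large $k$, each $\hol_xs_0$ lies in one of these balls. Choose $r_0\le\theta/12$ so small that $\|u\|\le3r_0$ implies $\sup_B|\hol_xu|\le\beta_f$ for all models $f$.

For each cluster $E$ pick $x\in E$ and a model $f$ for $\hol_xs_0$. Write $\hol_E=\hol_x$ and $\Phi_E=\Phi_x$, and put
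$$
Z_E=\{z\in Z_f:\Phi_E(z)\in E\},\qquad \Delta_E(s)=\Delta_{Z_E}(\hol_Es).
$$
Clusters with $Z_E$ empty contribute no function. By (c), $\Phi_E(Z_f)\subset\Sigma(s_0)$ for large $k$. Hence $z\in Z_E$ whenever $\Phi_E(\Omega_z)$ meets $E$.

\emph{Step 3: property \textup{(i)}.} Let $s_k$ be a sequence of sections in these balls. If $m(s_k)\to0$, then some $\hol_Es_k$ has a critical value tending to zero, so $\tau(s_k)\to0$ by \eqref{eq:hol}.

Conversely, suppose that $|s_k|+|\nabla s_k|\to0$ at points $y_k$. Then $y_k$ lies in a cluster $E_k$ for large $k$. Along a subsequence the model and the set $Z=Z_{E_k}$ are constant, and $\hol_{E_k}s_k\to g$. We may also assume that $\Phi_{E_k}^{-1}(y_k)$ converges, and the limit is a singular zero of $g$ in $\bar B_R$. By (b) it lies in some $\Omega_z$, and then $z\in Z$. So $\Delta_{E_k}(s_k)\to\Delta_Z(g)=0$. In the holomorphic case $\hol_Es$ represents $s$ exactly, and the same reasoning shows that $\Delta$ vanishes precisely on the singular sections.

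\emph{Step 4: the flow.} Let $\Delta(s)\ne0$ and $g=\hol_Es$. By \eqref{eq:dDelta}, the logarithmic derivative of $\Delta_{Z_E}$ at $g$ is
$$
\ell_E(h)=\sum_ih(x_i)/g(x_i).
$$
Let $\|\ell_E\|$ be the supremum of $|\ell_E(h)|$ over the holomorphic $h$ with $|h|_0\le1$ on the $\rho$-neighborhood of $Z_E$. There are finitely many models, so Lemma \ref{lem:loj} gives uniform $c>0$ and $\alpha<1$ with $\|\ell_E\|\ge c|\Delta_E(s)|^{\alpha-1}$.

For $Q\in\Pol_d^{Z_E}$ put $\sigma_E(Q)=\sum_z\sigma_{\Phi_E(z),Q_z}$. Up to a unitary change of $Q$, the function $\hol_E\sigma_E(Q)$ is $o(1)|Q|$-close to $\sum_zQ_z^{[z]}$ on $B$. By Lemma \ref{lem:interp}, the functional $Q\mapsto\ell_E(\hol_E\sigma_E(Q))$ therefore has norm at least $\|\ell_E\|/2A$ for large $k$. Let $Q_E(s)$ be the unit vector maximizing its real part, and define
$$
\xi(s)=\sum_E\sigma_E(Q_E(s)).
$$
This is a smooth vector field off $\{\Delta=0\}$, with values in a fixed finite-dimensional subspace. The clusters are $S$-separated, so \eqref{eq:decay} gives $\|\xi\|\le C_1$.

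The $\rho$-neighborhood of $Z_E$ is at distance at least $S/2$ from the other clusters. By \eqref{eq:S} and \eqref{eq:hol}, their total contribution to $|\hol_E\xi|_0$ on this neighborhood is at most $1/4A$. Hence
$$
\re\ell_E(\hol_E\xi)\ge\frac{\|\ell_E\|}{4A}\ge\frac c{4A}|\Delta_E|^{\alpha-1}\qquad\text{for every }E.
$$
So along the flow $\Theta_t$ of $\xi/C_1$, all the functions $|\Delta_E|^{1-\alpha}$ increase at a rate bounded below. In particular the flow stays away from $\{\Delta=0\}$ and exists for $t\le r_0$. This proves (ii), with $N=1/(1-\alpha)$.
\end{proof}

\begin{corollary}\label{cor:push}
Let $G_k$ be sparse and $P=[0,1]^l$. There are $\eta>0$ and a function $a\mapsto a^\flat>0$ with the following property. Given $a,\e>0$, for large $k$ every map $s:P\to G_k$ with $\tau\ge\e$ has a homotopy in $\cH_k$ which moves sections by at most $1/2$ and ends in $\{\tau\ge\eta\}$. It keeps $\tau\ge\e^\flat$ everywhere, and $\tau\ge a^\flat$ at the points where $\tau\ge a$ initially. In the holomorphic case the same holds with the conditions $\tau\ge\e$ and $\tau\ge\e^\flat$ replaced by $\tau>0$.
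\end{corollary}

\begin{proof}
Take a coloring on whose boxes $s$ varies by less than $r_0$, and use one value of $s$ on each box as the center $s_0$. For $i=1,\dots,2^l$ in turn, apply $\Theta_{t\chi_i(p)}$ on the boxes of color $i$, with $t$ running from $0$ to $t_0=2^{-l}\min(r_0,1/2)$. By Proposition \ref{prop:local}, each of these $2^l$ moves turns a lower bound for $\tau$ into another that depends only on it. In the holomorphic case it also preserves $U_k$. For each $p$, a move with $\chi_i(p)=1$ achieves $m\ge ct_0^N$, whatever the initial bound.
\end{proof}

\section{Existence of sparse families}\label{sec:sparse}

A generic algebraic family with a fixed number of parameters contains only hypersurfaces with few singularities. We now prove the estimated form of this fact.

\begin{proposition}\label{prop:sparse}
Let $\sigma=(\sigma^0,\dots,\sigma^j)$ be bounded sequences in $\cH_k$, and let $\delta>0$.
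\begin{enumerate}
\item Given $T>0$ and a bounded sequence of continuous maps $s:P=[0,1]^l\to\cH_k$, there are continuous $u:P\to\cH_k$ with $\|u_p\|\le\delta$ such that $\{s_p+u_p+v\cdot\sigma:\ p\in P,\ |v|\le T\}$ is sparse.
\item There are $u^0,\dots,u^j\in\cH_k$ of norm at most $\delta$ such that $\{v\cdot(\sigma+u):|v|=1\}$ is sparse.
\end{enumerate}
Both statements remain true if $R(\mu)$ is replaced by any larger function of $\mu$.
\end{proposition}

We use random perturbations in place of Donaldson's iteration; a probabilistic approach to estimated transversality was suggested in \cite{SZ}. The tool is the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Consider finitely many events, each of probability at most $\pi_0$ and each mutually independent of all but at most $d_0$ of the others. If $e\pi_0(d_0+1)\le1$, then with positive probability none of them occurs.

We also need a fact due to Tougeron \cite{To}, whose proof we recall.

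\begin{lemma}\label{lem:toug}
There are algebraic sets $\Sigma_r\subset\Pol_r$, with codimensions tending to infinity, such that a germ has Milnor number at least $r$ if and only if its $r$-jet lies in $\Sigma_r$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, the dimensions of $\mathcal O/(\bd f,\mathfrak m^i)$ increase strictly until they reach the Milnor number. So the condition is $\dim\mathcal O/(\bd f,\mathfrak m^r)\ge r$, which is algebraic in the $r$-jet. Every $f\in\Pol_r$ is the $r$-jet of $f+\sum z_i^{r+1}$, which has finite Milnor number. Hence, for large $r'$, the set $\Sigma_{r'}$ lies in the preimage of $\Sigma_r$ and contains none of its irreducible components.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
In both cases we have a bounded family $s_{p,v}$, continuous in $p$ and uniformly Lipschitz in $v$, with at most $l'=l+2j+2$ real parameters. We perturb it by $\sum_ia_i(v)u^i_p$. In (i) there is one term, with coefficient $1$. In (ii) $P$ is a point and $a_i=v_i$.

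Let $\Lambda\subset M$ be a maximal $1$-separated set. For $x\in\Lambda$ and $z\in\bar B_2$, let $j^r_{x,z}s\in\Pol_r$ be the $r$-jet at $z$ of $\hol_xs$, defined using $\bar B_3$. We consider two systems of \emph{tests}, each test having a \emph{target}.
\begin{itemize}
\item[(A)] For each $x\in\Lambda$, the maps $j^r_{x,z}$ with $z\in\bar B_2$. The target is $\Sigma_r$, where $r$ is chosen so that its real codimension exceeds $2n+l'$.
\item[(B)] For each tuple $x_1,\dots,x_q\in\Lambda$ with mutual distances in $[D_0,3R]$, the maps $(j^1_{x_i,z_i})_{i\le q}$ with $z_i\in\bar B_2$. The target is $\{0\}$. Here $r=1$, we fix $q$ with $2q>l'$, and $R$ will be chosen below.
\end{itemize}
In each system the real codimension of the target exceeds the number of real parameters $(p,v,z)$. Restrict a test to the peak sections centered at its own points. By Lemma \ref{lem:peak}(iii) we get a linear endomorphism of $\Pol_r$, or of $\Pol_1^q$, with uniformly bounded inverse. In (B) this requires $D_0$ to be large in terms of $q$ only, and we fix such a $D_0$.

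\emph{Claim. For either system and any $\delta>0$ there are $\eta>0$ and, for large $k$, a perturbation of size at most $\delta$ after which all test values are at distance at least $\eta$ from their targets.}

Subdivide $P$ into equal boxes on which $s_{p,v}$ varies by at most $\eta$ for each $v$. At each vertex, and for each $i$, let $u^i=\sum_{x\in\Lambda}\sigma_{x,Q_x}$. Here all the $Q_x$ are independent and uniformly distributed in a fixed ball of $\Pol_r$, so small that $\|u^i\|\le\delta$. Extend $u^i$ multilinearly over the boxes.

Given a test, truncate these sums to the points $x$ within distance $D=C\log(1/\eta)$ of it. For suitable $C$ this changes its values by at most $\eta$. To each test and each box attach the event that some truncated value lies within $2\eta$ of the target.

Up to an error $O(\eta)$, the values are uniformly Lipschitz in $v$, $z$ and the rescaled coordinates of the box. So the event forces a value within $C\eta$ of the target at some point of an $\eta$-net of parameters. At such a point, one of the random sections has a coefficient bounded away from zero. Condition on all the variables except its polynomials at the points of the test. The value then has bounded density and bounded support. It therefore lies within $C\eta$ of the algebraic target with probability $O(\eta^{\rm codim})$. Summing over the net, the event has probability $O(\eta)$.

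The event is mutually independent of all events whose boxes share no vertex with its box, or whose truncated sums involve disjoint sets of points. This leaves $O(D^{2n})$ others. None of the constants depends on $k$ or $\eta$, and $\eta\log^{2n}(1/\eta)\to0$. So the local lemma proves the claim.

\smallskip
Apply the claim to (A), with $\delta/2$. Every point of $M$ is within distance $1$ of $\Lambda$, so the flat limits of the new family have only isolated singular zeros. By compactness and semicontinuity there are $\mu_0\ge1$ and $\delta'\le\delta/2$ such that, after any further perturbation of size $\delta'$, all flat limits have $\Mil_{D_0+2}\le\mu_0$. Changing the centers of the charts, the same bound holds on balls of radius $D_0+2$ about any point.

Put $\mu=q\mu_0$ and $R=R(\mu)$, and apply the claim to (B), with $\delta'$. Now no flat limit has $q$ singular zeros in $\bar B_R$ at mutual distances greater than $D_0+2$. So its singular zeros in $\bar B_R$ are covered by fewer than $q$ closed balls of radius $D_0+2$, and $\Mil_R\le\mu$.
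\end{proof}

\section{The hyperplane section theorem}\label{sec:HL}

The classical proofs of Lefschetz theorems rest on the observation of Andreotti and Frankel \cite{AF} that a strictly plurisubharmonic function increases to second order in at least half of the real directions. We only have local equations for the dual variety. So we localize the argument, in the manner of the bump method of Andreotti and Grauert \cite{AG}.

\begin{lemma}\label{lem:bump}
Given $j$ and $\gamma,r>0$ there is $c_0>0$ with the following property. Let $P$ be a box of dimension $l\le j$. Let $F_p$ be holomorphic functions and $\varphi_p$ smooth real functions near $\bar B_r\subset\C^{j+1}$, continuous in $p\in P$ for the $C^2$-topology. Suppose that $F_p(0)\ne0$ and that $\varphi_p-\gamma|w|^2$ is plurisubharmonic. Then for each $\kappa>0$ there is a homotopy $w_t:P\to B_r$, with $w_0=0$, such that
$$
F_p(w_t(p))\ne0,\qquad \varphi_p(w_t(p))\ge\varphi_p(0)-\kappa,\qquad\varphi_p(w_1(p))\ge\varphi_p(0)+c_0-\kappa.
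$$
\end{lemma}

\begin{proof}
Take a smooth $\beta$ supported in $B_{r/2}$ with $0\le\beta\le\beta(0)=c_0$, where $c_0>0$ is so small that $\beta+\gamma|w|^2/2$ is plurisubharmonic. We may assume $|F_p|\le1$. Choose $b>0$ with $b\log|F_p(0)|\ge-\kappa/2$ for all $p$, and put
$$
\psi_{p,t}=\varphi_p-\varphi_p(0)-c_0+(1-t)\beta+b\log|F_p|.
$$
Then $\psi_{p,0}(0)\ge-\kappa/2$. Starting from $w=0$, we shall alternately deform $w:P\to B_r$ and increase $t$ from $0$ to $1$, keeping $\psi_{p,t}(w(p))\ge-\kappa$. This implies all three conclusions.

The set $\{\psi\ge-\kappa\}\subset P\times[0,1]\times\bar B_r$ is compact and misses $\{F=0\}$. At each of its points, the quadratic Taylor term of $\psi_{p,t}$ is a hermitian form $\ge\gamma|\cdot|^2/2$ plus the real part of a complex quadratic form. Diagonalizing the latter, we see that it is non-negative on a real subspace $W$ of dimension $j+1$. By compactness there is $\varrho<r/8$ such that, within distance $3\varrho$ of the point, $F\neq0$ and the quadratic term is at least $\gamma|\cdot|^2/4$ on the same $W$.

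Fix $t$ and the current map $w$. Take a coloring on whose boxes $(p,w(p))$ varies by less than $\varrho$, and give each box the subspace $W$ of one of its points. Multiply the $\chi_i$ by a cut-off equal to $1$ where $|w(p)|\le5r/8$ and to $0$ where $|w(p)|\ge3r/4$. For $i=1,\dots,2^l$ in turn, do the following on each box of color $i$. Let $g(p)\in W$ be the projection of the gradient of $\psi_{p,t}$ at $w(p)$. Since $l<\dim W$, there is a nowhere vanishing continuous map $g'$ to $W$ arbitrarily close to $g$. Move $w(p)$ in the direction $g'(p)$ by the distance $2^{-l}\varrho\chi_i(p)$.

By Taylor's formula, and up to losses as small as we wish, $\psi_{p,t}(w(p))$ does not decrease during these moves. Moreover it gains $c_1=\gamma(2^{-l}\varrho)^2/4$ at every $p$ whose final position is in $B_{r/2}$. Now increase $t$ by $c_1/c_0$, or up to $1$ if that is less. This lowers $\psi$ by at most $c_1$, and only on $B_{r/2}$. So the net loss is arbitrarily small. The number of repetitions needed to reach $t=1$ is fixed in advance, and we can keep the total loss below $\kappa/2$.
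\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
Let $P=[0,1]^l$. Arguing by contradiction, it suffices to treat a sequence of subspaces $V=V_k$ and maps $s:P\to X_\e$ with $s(\bd P)\subset N_\delta(V)$. We shall construct a bounded, uniformly transverse homotopy which keeps $\bd P$ in $N_\delta(V)$ and ends in $N_\delta(V)$. As usual, such a homotopy of pairs can be converted into one relative to $\bd P$.

Normalize so that $\|s_p\|=1$. Give $V$ a hermitian norm with $|v|\le\|v\|\le C_j|v|$, where $C_j$ depends only on $j$. The function
$$
\cD(u)=\delta\|u\|-\dist(u,V)
$$
is $2$-Lipschitz and convex on each coset of $V$, and $N_\delta(V)=\{\cD>0\}$.

\emph{Step 1: preparation.} By a partition of unity, choose a continuous $a:P\to V$ with $\|a_p\|\le2$ everywhere and $\|s_p-a_p\|<\delta$ on $\bd P$. Deform $s$ linearly to $s+\e a/4$. This keeps $\tau\ge\e/2$ and does not change the distance to $V$. On $\bd P$ we have $\|s+ta\|\ge1+t(1-\delta)$. So $\cD$ stays positive there, and ends at least $10\zeta$, where $\zeta=\delta(1-\delta)\e/40$.

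Put $T=2+12/\delta$. By Proposition \ref{prop:sparse}(i), after a further perturbation of $s$ of size $\zeta$ the sequence
$$
G_k=\{s_p+v:\ p\in P,\ v\in V,\ |v|\le T+1\}
$$
is sparse. We now have $\tau(s_p)\ge\e/4$ and $\|s_p\|\le2$, and $\cD(s_p)\ge8\zeta$ on $\bd P$. Also $\cD(s_p+v)\ge10$ for $|v|\ge T$.

Let $\varphi_p(v)$ be a mollification in $v$ of $\cD(s_p+v)$, plus $\gamma|v|^2$. The scale and $\gamma>0$ can be chosen independently of $k$ so that $|\varphi_p(v)-\cD(s_p+v)|\le\zeta$ for $|v|\le T+2$. The function $\varphi_p-\gamma|v|^2$ is convex.

\emph{Step 2: the homotopy.} Let $r_0$ be given by Proposition \ref{prop:local} for $G_k$. Put $r=2^{-l}\min(1,r_0/2C_j)$, and let $c_0$ be given by Lemma \ref{lem:bump}. We perform $\lceil5/c_0\rceil$ rounds of $2^l$ moves each. Choose $\kappa>0$ so that $\kappa$ times the total number of moves is at most $\min(\zeta,r_0/2)$.

At each stage we have a continuous $v:P\to V$ with $|v|\le T+1$, and a uniformly transverse family $u_p$. The error $\|u_p-s_p-v(p)\|$ grows by at most $\kappa$ per move. Initially $v=0$ and $u=s$.

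At the start of a round, take a coloring on whose boxes $s_p+v(p)$ varies by less than $r_0/2$. Use one of its values on each box as the center $s_0\in G_k$ in Proposition \ref{prop:local}. Multiply the $\chi_i$ by a cut-off equal to $1$ where $\varphi_p(v(p))\le2$ and to $0$ where $\varphi_p(v(p))\ge3$. Only values with $|v(p)|\le T$ will change, so the bound $|v|\le T+1$ persists. By the choice of $r$, all the sections used on a box during the round lie in $B(s_0,2r_0)$.

The $i$-th move takes place on the boxes of color $i$. Apply Lemma \ref{lem:bump} there to the functions
$$
F_p(w)=\Delta(u_p+w)\qquad\text{and}\qquad \varphi_p(v(p)+w).
$$
We have $F_p(0)\ne0$ for large $k$, because $u$ is uniformly transverse. Deform $u$ by the two successive homotopies
$$
\Theta_{t\kappa\tilde\chi_i(p)}(u_p),\qquad\text{then}\qquad\Theta_{\kappa\tilde\chi_i(p)}\big(u_p+w_{t\chi_i(p)}(p)\big),\qquad t\in[0,1].
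$$
During the second, deform $v(p)$ to $v(p)+w_{t\chi_i(p)}(p)$.

Throughout the first homotopy we have $m\ge m(u_p)$. The same holds in the second where $\chi_i(p)=0$. Where $\chi_i(p)>0$ we have $\tilde\chi_i(p)=1$, and hence $m\ge c\kappa^N$, however close $u_p+w$ comes to $\{\Delta=0\}$. So the move is uniformly transverse, by Proposition \ref{prop:local}(i). The number of moves is independent of $k$, so the whole homotopy is uniformly transverse.

\emph{Step 3: conclusion.} The total loss in $\varphi_p(v(p))$ over all moves is at most $\zeta$. Apart from these losses, $\varphi_p(v(p))$ gains $c_0$ in each round that starts with $\varphi_p(v(p))\le2$. It is initially at least $-3$, so it ends at least $2-\zeta$ for every $p$. On $\bd P$ it is initially at least $7\zeta$, so it is always at least $6\zeta$. Finally, $\cD(u_p)\ge\varphi_p(v(p))-3\zeta$ throughout. So $\bd P$ stays in $N_\delta(V)$, and the whole family ends there.
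\end{proof}

\begin{proposition}\label{prop:holHL}
In the holomorphic case, for $V\subset\cH_k$, Theorem \ref{thm:HL} holds with each $X_\e$ replaced by $U_k\cap X_\e$. Moreover, for large $k$ the pair $(U_k,U_k\cap N_\delta(V))$ is $j$-connected.
\end{proposition}

\begin{proof}
All the perturbations above lie in $\cH_k$, which gives the first claim. For large $k$ the complement of $U_k$ is a hypersurface $\{\Delta=0\}$. Fix such a $k$. By compactness, $\cD\ge8\zeta$ on $\bd P$ for some small $\zeta>0$. Define $T$ and $\varphi_p$ as before, and run Steps 2 and 3 with $r_0=1$ and this global equation $\Delta$, omitting the flows $\Theta$.
\end{proof}

\section{The symplectic invariants}\label{sec:inv}

In Theorem \ref{thm:HL} the transversality constant gets worse. If $V$ is sparse, we can afterwards improve it to a level that does not depend on where we started.

\begin{proposition}\label{prop:compress}
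Given $l\ge0$ and $a>0$ there is $b=b(l,a)\in(0,a]$ with the following properties.
\begin{enumerate}
\item For each $\e\le a$ there is $\e'>0$ such that, for large $k$, every map $(D^l,\bd D^l)\to(X_\e,X_a)$ is homotopic in $X_{\e'}$, relative to the boundary, to a map into $X_b$.
\item If $M$ is K\"ahler and $k$ is large, every map $(D^l,\bd D^l)\to(U_k,U_k\cap X_a)$ is homotopic in $U_k$, relative to the boundary, to a map into $U_k\cap X_b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:sparse}(ii) with $\sigma=0$ and $j=l$. The zero function is not a flat limit of a sparse sequence, so the sections obtained are uniformly independent. They span a subspace $V\subset\cH_k$ of dimension $l+1$ whose unit sphere is sparse. For small $\delta$, the unit vectors of $N_\delta(V)\cap\cH_k$ form a sparse sequence $G_k$. Let $\eta$ be given by Corollary \ref{cor:push}. These choices depend only on $l$.

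Apply Theorem \ref{thm:HL} to the two cells of $\bd D^l$ in turn. This moves the boundary into $N_\delta(V)$ within $X_{a_1}$, where $a_1\le a$ depends only on $l$ and $a$. Extend the homotopy over $D^l$ using a collar. Apply Theorem \ref{thm:HL} once more to move the whole disk into $N_\delta(V)$, relative to its boundary. Normalize the sections and apply Corollary \ref{cor:push}.

The disk ends in $X_b$, with $b=\frac12\min(a_1,a_1^\flat,\eta)$, and the boundary never leaves $X_b$. This homotopy of pairs gives one relative to the boundary, which proves (i). For (ii), argue in the same way in the holomorphic case, using Proposition \ref{prop:holHL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Write $\Pi(\e,\e')=\im(\pi_l(X_\e)\to\pi_l(X_{\e'}))$.

\emph{The constants.} By \cite{Do96,Au97}, $X_a$ is non-empty for some $a>0$ and all large $k$, uniformly along a path of almost complex structures. Take the base point in $X_a$, and put $\e_0=b(l,a)$ and $\e_1=b(l+1,\e_0)$. Let $\e\le\e_0$, and let $\e'\le\min(\e,\e_1)$ be at most the constant in Proposition \ref{prop:compress}(i). Then the natural map
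$$
\Pi(\e_0,\e_1)\to\Pi(\e,\e')
$$
is onto for large $k$, by that proposition applied to spheres. It is injective by the same proposition applied to null-homotopies $(D^{l+1},\bd D^{l+1})\to(X_{\e'},X_{\e_0})$. Call such a pair $(\e,\e')$ \emph{stable}. All the natural maps between the groups of stable pairs are isomorphisms for large $k$.

\emph{The base point.} Let $V$ be spanned by a section in $X_a$. For small $\delta$, each point of $N_\delta(V)$ is joined to $V-\{0\}$ by a segment in $X_{a/2}$. By Theorem \ref{thm:HL} with $j=0$, any two points of $X_a$ are therefore joined in $X_\e$, for some $\e$ depending only on $a$.

\emph{The almost complex structure.} Join two compatible structures by a smooth path, along which all our constants are uniform. It suffices to compare $J$ and $J'$ on the path whose distance is less than a constant independent of $k$. If $\|s\|_J=1$, then $|\bbd_{J'}s|\le C(|J-J'|+k^{-1/2})$. So Lemma \ref{lem:peak} gives a constant $C$ with the following property. For any $\e$, if $J'$ is close enough to $J$ and $k$ is large, then for all $s\in X_\e(J)$:
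\begin{itemize}
\item $K_{J'}s\in X_{\e/C}(J')$;
\item the segment from $s$ to $K_JK_{J'}s$ lies in $X_{\e/C^2}(J)$;
\item the segment from $s$ to $K_{J'}s$ lies in $\Gamma_s(L^{\ox k})$.
\end{itemize}
The same holds with $J$ and $J'$ exchanged.

Fix four pairs, stable for base points in $X_{a/C^3}$, each smaller than the preceding one by a factor of at least $C$ in both entries. For $J'$ close to $J$ we obtain homomorphisms between the corresponding groups,
$$
\Pi^{(1)}(J)\xrightarrow{K_{J'}}\Pi^{(2)}(J')\xrightarrow{K_J}\Pi^{(3)}(J)\xrightarrow{K_{J'}}\Pi^{(4)}(J').
$$
Up to change of base point, the composite of two consecutive arrows is the natural map, which is an isomorphism. Hence the middle arrow is an isomorphism.

All the isomorphisms so far commute with the maps to $\pi_l(\Gamma_s(L^{\ox k}))$, up to change of base point. Since $\pi_{\e,k,J}$ is the image of $\Pi_1(M,k)$, it is independent of $\e$ and $J$.

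\emph{The connection.} The hermitian bundle $L$ is determined up to isomorphism by $c_1(L)$. Two connections with curvature $-i\omega$ differ by $i\vartheta$, with $\vartheta$ closed. After a gauge transformation, the induced connections on $L^{\ox k}$ differ by a harmonic form in a fixed bounded set. This form and its derivatives are $O(k^{-1/2})$ in the metric $g_k$. So the two norms are uniformly equivalent, and the two functions $\tau$ differ by $O(k^{-1/2})\|s\|$. The four-term argument above applies, with the identity in place of $K_J$ and $K_{J'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $K$ be the Bergman projection. By Lemma \ref{lem:peak}, for any $\e$ and large $k$ it maps $X_\e$ into $U_k\cap X_{\e/C}$, and the segment from $s$ to $Ks$ lies in $X_{\e/C}$. So we may take a holomorphic base point in some $X_a$, and $K$ induces a homomorphism $\Pi(\e,\e')\to\pi_l(U_k)$.

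If $\e\le b(l,a)$ this is onto, by Proposition \ref{prop:compress}(ii), because $K$ fixes $U_k$. Suppose that the projection of a sphere in $X_\e$ is null-homotopic in $U_k$. By the same proposition it is null-homotopic in $X_b$, where $b=b(l+1,\e/C)$. So is the original sphere. Hence the homomorphism is injective once $\e'\le b$.

The last assertion follows from Proposition \ref{prop:compress}(ii), by induction over the skeleta.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Give $L_i$ a metric with curvature $-i\omega_i$, and identify the two manifolds and the two hermitian bundles by means of the symplectomorphism. By Theorems \ref{thm:inv} and \ref{thm:kahler}, the two groups $\pi_l(U_k)$ are isomorphic. The isomorphism is composed of maps induced by complex linear operators and changes of base point. So for $l=1$ it preserves the class of the \emph{scalar loop} $t\mapsto e^{it}s$. This class has infinite order, since the equation of the dual variety is homogeneous of positive degree. By the homotopy sequence of the $\C^*$-bundle $U_k\to\PP U_k$, we have $\pi_l(\PP U_k)=\pi_l(U_k)$ for $l\ge2$, and $\pi_1(\PP U_k)$ is the quotient of $\pi_1(U_k)$ by the scalar loop.
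\end{proof}

\section{Lefschetz pencils and the fundamental group}\label{sec:pencil}

By Zariski's theorem, the loops in a generic pencil generate the fundamental group of the complement of the dual variety. We finish with its symplectic version.

A \emph{Donaldson pencil} is a bounded sequence $(s^0,s^1)$ in $\Gamma_k$ whose joint flat limits $(f^0,f^1)$ have the following property: every singular zero of a non-trivial combination of $f^0$ and $f^1$ is nondegenerate, and is not a zero of $f^0$. This is the limit form of the transversality conditions attained in \cite{Do99}. By compactness, it survives perturbations of small norm.

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
For $\|e\|<\delta$ put $\phi_e=(s^1+e)/s^0$. Let $\delta$ be small and $k$ large. Then the zeros $p_1(e),\dots,p_N(e)$ of $\bd\phi_e$ are uniformly nondegenerate, and for some $c>0$ they are $c$-separated and lie in $\{|s^0|\ge c\}$. They depend differentiably on $e$, with bounded derivatives. The values $\lambda_i(e)=\phi_e(p_i(e))$ are bounded, and
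\begin{equation}\label{eq:dlambda}
d\lambda_i(e)\,h=(h/s^0)(p_i(e))+O(k^{-1/2})\|h\|.
\end{equation}
Put
$$
W_\delta=\{(\lambda,e):\ \lambda\in\C,\ \|e\|<\delta,\ \lambda\ne\lambda_i(e)\text{ for all }i\},\qquad \mathsf S(\lambda,e)=s^1+e-\lambda s^0.
$$
Passing to flat limits shows that a sequence $\mathsf S(\lambda,e)$ stays in some $X_\e$ if and only if $\min_i|\lambda-\lambda_i(e)|$ is bounded below.

\emph{Step 1: a map to $X_\eta$.} By Proposition \ref{prop:sparse}(ii), after a small perturbation we may assume that the unit sphere of $V=\langle s^0,s^1\rangle$ is sparse. We may take $\mu\ge2$, and $R$ as large as we wish in terms of $\mu$ and $c$. Then, for small $\theta$ and any $\lambda$, a ball of radius $R/2$ contains at most $\mu$ of the points $p_i(0)$ with $|\lambda_i(0)-\lambda|\le2\theta$.

Prescribe unit complex numbers $n_i$ for these $i$. Let $h=\sum\sigma_{p_i(0),Q_i}$, where $Q_i\in\Pol_\mu$ represents $n_is^0$ at $p_i(0)$ and vanishes at the other such points within distance $R/2$. The $Q_i$, and hence $\|h\|$, can be bounded independently of $R$. By \eqref{eq:dlambda}, if $R$ is large and $\delta$ small, then $|d\lambda_i(e)h-n_i|\le1/4$ for all $\|e\|<\delta$. We may also assume $|\lambda_i(e)-\lambda_i(0)|\le\theta/2$.

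A partition of unity now gives a bounded continuous $h(\lambda,e)$ on $W_{\delta/2}$ with
$$
\Big|d\lambda_i(e')\,h(\lambda,e)-\frac{\lambda_i(e)-\lambda}{|\lambda_i(e)-\lambda|}\Big|\le\frac12\qquad\text{if }|\lambda_i(e)-\lambda|\le\theta\text{ and }\|e'\|<\delta.
$$
Put $H_t(\lambda,e)=(\lambda,e+th(\lambda,e))$ for $0\le t\le t_0$, with $t_0$ small. It increases by at least $t/2$ each distance $|\lambda_i-\lambda|$ that is at most $\theta$, and keeps the others above $\theta/2$. So $H_t$ maps $W_{\delta/2}$ to $W_\delta$, and $\Psi=\mathsf S\circ H_{t_0}$ maps $W_{\delta/2}$ to $X_\eta$ for some $\eta>0$.

\emph{Step 2: $\Psi_*:\pi_1(W_{\delta/2})\to\Pi_1(M,k)$ is onto.} Take the base point $\mathsf S(\lambda_*,0)$, with $|\lambda_*|>1+\sup|\lambda_i|$. By Theorem \ref{thm:HL} with $j=1$, any class is represented by a uniformly transverse loop $as^0+bs^1+e$, with $|a|^2+|b|^2=1$ and $\|e\|$ as small as we wish.

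Where $|b|$ is less than a small constant $b_0$, such a section is close to a multiple of $s^0$. So we may make $b$ nowhere zero and push it radially to $|b|\ge b_0$, keeping uniform transversality. The loop is now $b\,\mathsf S(-a/b,e/b)$. Thus it is the product of a power of the scalar loop and the image under $\mathsf S$ of a loop in $W_{\delta/2}$. The scalar loop is itself represented by the image of a large circle in the $\lambda$-plane. On these loops, $\mathsf S\circ H_t$ is a uniformly transverse homotopy from $\mathsf S$ to $\Psi$.

\emph{Step 3: reduction to one pencil.} This is Zariski's argument; compare \cite[Theorem 4.2]{AMP}. The interpolation of Step 1 also applies to any two of the points $p_i$. So $\lambda_i-\lambda_{i'}$ is a submersion for $i\ne i'$. Hence the $\lambda_i(e)$ are distinct off finitely many submanifolds of real codimension $2$, and loops in $W_{\delta/2}$ can be made to avoid these. Over their complement, $W_{\delta/2}$ is a fiber bundle with the section $\lambda=\lambda_*$, and this section extends over the whole ball. Therefore $\pi_1(W_{\delta/2})$ is generated by a single fiber $\C-\{\lambda_i(e_0)\}$, where $e_0$ is generic and as small as we wish.

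\emph{Step 4: symplectic fibers.} At $p_i(e)$ we have $d\phi_e=\bbd\phi_e=O(k^{-1/2})$. Subtract this linear term from $\phi_e$ in normal coordinates, using a cut-off on a small ball of fixed radius. Call the result $\hat\phi_e$. Near $p_i$ we then have $|\bbd\hat\phi_e|\le Ck^{-1/2}d(\cdot,p_i)$ and $|\bd\hat\phi_e|\ge C^{-1}d(\cdot,p_i)$. Away from the $p_i$, all the members of the pencil are uniformly transverse.

So $\hat{\mathsf S}(\lambda,e)=s^0(\hat\phi_e-\lambda)$ lies in $\Gamma_s(L^{\ox k})$ exactly when $(\lambda,e)\in W_\delta$. It differs from $\mathsf S$ by $O(k^{-1/2})$ in $C^3$. Hence $\Psi\simeq\hat{\mathsf S}\circ H_{t_0}\simeq\hat{\mathsf S}$ as maps to $\Gamma_s(L^{\ox k})$. By Steps 2 and 3, the pencil $(s^0,s^0\hat\phi_{e_0})$ has all the required properties.
\end{proof}

What remains open is the comparison with symplectic hypersurfaces that satisfy no estimates.

\begin{question}\label{question}
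Is $\Pi_l(M,k)\to\pi_l(\Gamma_s(L^{\ox k}))$ injective for large $k$?
\end{question}

By Theorem \ref{thm:kahler}, for a projective manifold this is a parametric form of the symplectic isotopy problem. It asks whether a sphere of smooth algebraic hypersurfaces that contracts through symplectic hypersurfaces must also contract through algebraic ones.

\end{document}
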